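# Weak backward error analysis for fast–slow partially hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract** We consider the deterministic maps $F_\varepsilon(x,\theta)=(f(x,\theta),\theta+\varepsilon\omega(x,\theta))$, where $f(\cdot,\theta)$ is expanding, and analyze them as numerical schemes for a diffusion. We show that the law of the slow variable solves a modified Fokker–Planck equation up to terms of arbitrarily high order, uniformly in time. We deduce the rate of mixing, with no assumption on the central Lyapunov exponents. If the averaged drift vanishes identically, in any dimension, or is a nonvanishing vector field on the circle, there is a unique physical measure, correlations decay at the optimal rate $\varepsilon^2$, and the invariant density has an expansion to all orders in $\varepsilon$. In the first case the spectral gap is asymptotic to $\varepsilon^2$ times that of the limit diffusion. For a drift on the circle with a single sink, we obtain the rate $\varepsilon$.

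## 1 Introduction

Backward error analysis explains the long time behavior of a numerical scheme by exhibiting a modified equation which the scheme solves to high order. For stochastic differential equations, its weak form was developed by Debussche and Faou [6] and extended to the Langevin process by Kopec [17]. One step of the scheme is expanded in powers of the time step $\delta$,
$$\mathbb E\phi(X_1)\sim\sum_{j\ge0}\delta^jA_j\phi ,$$
and this series is written as the exponential of a modified generator. The local errors are then summed by means of estimates on the derivatives of the solution of the Kolmogorov equation. This gives an expansion of the invariant measures, as in [19], and exponential mixing up to an error $O(\delta^N)$ for every $N$.

In this article we apply the method to a problem which involves no scheme and no noise. We consider the map
$$F_\varepsilon(x,\theta)=\big(f(x,\theta),\ \theta+\varepsilon\,\omega(x,\theta)\big),\qquad (x,\theta)\in\mathbb T^p\times\mathbb T^d, \tag{1.1}$$
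where each $f(\cdot,\theta)$ is expanding. For $\varepsilon=0$ the variable $\theta$ is conserved. For small $\varepsilon>0$ the map is partially hyperbolic, with almost neutral central directions. The problem is to decide whether $F_\varepsilon$ has a unique physical measure, and to find its rate of mixing as a function of $\varepsilon$.

Over $\varepsilon^{-1}$ iterations, the slow variable follows an averaged equation $\dot\theta=\bar\omega(\theta)$. Fluctuations and deviations on this time scale are studied in [2,9], and the comparison with a small noise diffusion in [10]. In [12], Dolgopyat shows that when $\bar\omega\equiv0$ the slow variable converges to a diffusion over $\varepsilon^{-2}$ iterations, and relates the invariant measures to this diffusion. The case $\bar\omega\equiv0$ is the one relevant to the derivation of transport laws from deterministic dynamics (see [13,18]).

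The known estimates on the rate of mixing concern $p=d=1$ and a drift with nondegenerate zeros. In [8], De Simoi and Liverani assume that the center is mostly contracting and obtain, for a single sink, the rate $\varepsilon/\log(1/\varepsilon)$. In [7], an almost optimal rate is obtained for a class of mostly expanding systems. In [5], Castorrini and Liverani prove quasi-compactness of the transfer operator on a Sobolev space for $p=d=1$, without an estimate of the gap. When $\bar\omega$ vanishes identically, or does not vanish at all, the diffusion approximation suggests the rate $\varepsilon^2$. To our knowledge this has remained open, even for $p=d=1$.

We settle both cases, the first in all dimensions. We also treat a single sink, with the rate $\varepsilon$ and without any condition on the central exponent. The statement is Theorem 2.5.

Weak backward error analysis alone gives mixing only up to an error. To remove this error we need two regularity estimates. The first is a Lasota–Yorke inequality, uniform in $\varepsilon$, which says that densities stay smooth at the scale $\varepsilon$ in $\theta$. It relies on the transversality mechanism of Tsujii [20,21], in the cotangent form used by Faure [14]. The link between transversality and cohomology goes back to [4,11,21]. The second estimate improves the scale to $\varepsilon^{31/32}$, by comparison with skew products and the spectral method for local limit theorems [16]. Each order of the expansion then gains a factor $\varepsilon^{1/32}$. Since all orders are available, the local error can be made much smaller than $\varepsilon^2$.

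In Section 2 we give the assumptions, the preliminary estimates and the main result. In Section 3 we expand one step of the transfer operator. In Section 4 we identify the modified generator and show that the iterates follow the modified flow. In Section 5 we study the long time behavior. The two regularity estimates are proved in the Appendix.

## 2 Preliminaries

### 2.1 Presentation of the system

Let $\mathbb T=\mathbb R/\mathbb Z$ and $p,d\ge1$. The maps $f:\mathbb T^{p+d}\to\mathbb T^p$ and $\omega:\mathbb T^{p+d}\to\mathbb R^d$ are $C^\infty$, and $f_\theta=f(\cdot,\theta)$. We assume:

**A-1:** There is $\Lambda>1$ such that $\|(D_xf)^{-1}\|\le\Lambda^{-1}$.

**A-2:** For all $\theta$ and all $\eta\in\mathbb R^d\setminus\{0\}$, the function $\eta\cdot\omega(\cdot,\theta)$ is not of the form $g\circ f_\theta-g+\text{const}$ with $g\in C^1(\mathbb T^p)$.

Assumption **A-2** is the usual nondegeneracy condition. It holds as soon as, for each $\theta$, the averages of $\omega$ along the periodic orbits of $f_\theta$ do not all lie in an affine hyperplane.

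The letters $C,c,\lambda$ denote positive constants, $q$ a constant in $(0,1)$, and $K$ an integer. They may change from line to line and depend on $f$, $\omega$ and fixed indices such as $k$ or $M$, but not on $\varepsilon$, $n$ or $\theta$. All statements hold for $\varepsilon$ small enough, with a threshold depending on the same data.

For small $\varepsilon$, the map $F_\varepsilon$ is a covering. Its transfer operator
$$Pu(z)=\sum_{F_\varepsilon(y)=z}\frac{u(y)}{|\det DF_\varepsilon(y)|}$$
satisfies $\int\phi\,Pu=\int u\,\phi\circ F_\varepsilon$. It preserves the integral and contracts $L^1$. We denote by $P_0$ and $T_\theta$ the transfer operators of $F_0$ and $f_\theta$, and by $\Pi u=\int u\,dx$ the slow marginal. Then $\Pi P_0=\Pi$, and $P_0$ commutes with multiplication by functions of $\theta$.

It is classical [3] that $T_\theta$ has a unique invariant probability density $\rho(\cdot,\theta)$, which is positive, and that for $j\ge1$, uniformly in $\theta$,
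$$\|T_\theta^ng\|_{C^j}\le Cq^n\|g\|_{C^j}\qquad\text{if }\textstyle\int g\,dx=0. \tag{2.1}$$
Integration by parts shows that, for a constant vector $V$ and the transfer operator $P$ of any covering $F$,
$$V\cdot\nabla(Pu)=P\operatorname{div}\big(u\,(DF)^{-1}V\big). \tag{2.2}$$

We use two families of norms. For $0<a\le1$, let
$$|u|_{k,a}=\sum_{|\alpha|+|\beta|\le k}a^{|\beta|}\,\|\partial_x^\alpha\partial_\theta^\beta u\|_{L^1}.$$
Next, we divide $\mathbb T^d$ into cubes $Q$ of side $1/\lfloor1/\varepsilon\rfloor$ and set
$$\|u\|_k=\varepsilon^{d/2}\sum_Q\Big(\sum_{|\alpha|+|\beta|\le k}\varepsilon^{2|\beta|}\int_{\mathbb T^p\times Q}|\partial_x^\alpha\partial_\theta^\beta u|^2\Big)^{1/2}.$$
In the variable $\vartheta=\theta/\varepsilon$, this is $\varepsilon^d$ times a sum of $H^k$ norms over cells of unit size. The Sobolev and Gagliardo–Nirenberg inequalities on each cell, and the Cauchy–Schwarz inequality, give
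$$|u|_{k,\varepsilon}\le C\|u\|_k\le C|u|_{k+p+d,\varepsilon},\qquad \|u\|_k\le C\|u\|_{L^1}^{1/2}\|u\|_{2k+p+d}^{1/2}, \tag{2.3}$$
$$c\|u\|_k\le\|u\|_{H^k}\le C\varepsilon^{-k-d/2}\|u\|_k. \tag{2.4}$$

**Lemma 2.1** *If $\Pi g=0$, then $|P_0^ng|_{k,a}\le Cq^n|g|_{k+p+1,a}$, uniformly in $a\in(0,1]$.*

*Proof* By (2.2), $[\partial_{\theta_i},P_0]u=-P_0\operatorname{div}_x(u\,(D_xf)^{-1}\partial_{\theta_i}f)$. Hence the iterated commutators of $P_0$ with $\partial_\theta$ have the form $P_0R$, where $R$ is a differential operator in $x$ and $\Pi R=0$.

By the Leibniz rule, $\partial_\theta^\beta P_0^ng$ is a sum of $O((1+n)^{|\beta|})$ terms. Each is obtained from some $\partial_\theta^{\beta'}g$, $\beta'\le\beta$, by applying $n$ factors $P_0$ and at most $|\beta|$ operators $R$, of total order at most $|\beta-\beta'|$. All the intermediate functions have zero mean in $x$. We apply (2.1), use the embedding $W^{j+p,1}(\mathbb T^p)\subset C^j$, and integrate in $\theta$. $\square$

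Taking $a=1$, we see that $\sum_{n\ge0}P_0^ng$ is smooth whenever $g$ is smooth and $\Pi g=0$. In particular $\rho=1+\sum_{n\ge0}P_0^n(P_01-1)$ is smooth in $(x,\theta)$.

### 2.2 The limit diffusion

Let $\bar\omega=\Pi(\rho\omega)$ and $\hat\omega=\omega-\bar\omega$. The symmetric Green–Kubo matrix $\sigma^2(\theta)$ is defined by
$$\eta\cdot\sigma^2\eta=\int(\eta\cdot\hat\omega)^2\rho\,dx+2\sum_{j\ge1}\int(\eta\cdot\hat\omega)\,(\eta\cdot\hat\omega)\circ f_\theta^j\,\rho\,dx .$$
With $g=\rho^{-1}\sum_{j\ge1}P_0^j(\rho\,\eta\cdot\hat\omega)$, the right-hand side equals $\int(\eta\cdot\hat\omega+g-g\circ f_\theta)^2\rho\,dx$. Thus $\sigma^2$ is smooth, and positive definite by **A-2**.

In Section 4.1 we determine a smooth vector field $b$ on $\mathbb T^d$. We set
$$L_0=\bar\omega\cdot\nabla,\qquad L_1=\tfrac12\sigma^2:\nabla^2+b\cdot\nabla,\qquad \mathcal G=\varepsilon L_0+\varepsilon^2L_1,\qquad S_t=e^{t\mathcal G}. \tag{2.5}$$
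A star denotes the adjoint for the Lebesgue measure. We distinguish three regimes:

**(I)** $\bar\omega\equiv0$, and $d$ is arbitrary.

**(II)** $d=1$ and $\bar\omega$ has no zero.

**(III)** $d=1$ and $\bar\omega$ has exactly two zeros $\theta_\pm$, with $\bar\omega'(\theta_-)<0<\bar\omega'(\theta_+)$.

We put $N_\varepsilon=\varepsilon^{-2}$ in regimes (I) and (II), and $N_\varepsilon=\varepsilon^{-1}$ for every other $\bar\omega$.

**Lemma 2.2** *For any $\bar\omega$, $j\ge0$ and $t>0$,*
$$\|S_t\phi\|_{C^j}\le C\big(\varepsilon^2\min(t,N_\varepsilon)\big)^{-j/2}\|\phi\|_\infty. \tag{2.6}$$
*In regimes (I)–(III), if $\int m=0$, then*
$$\|S_t^*m\|_{L^1}\le C_\varepsilon e^{-\lambda t/N_\varepsilon}\|m\|_{L^1}, \tag{2.7}$$
*where $C_\varepsilon=C$ in (I) and (II), and $C_\varepsilon=C\varepsilon^{-2}$ in (III).*

*Proof* Let $\Theta_s$ be the flow of $\bar\omega$. The maps $\Theta_{\pm\varepsilon t}$, $0\le t\le N_\varepsilon$, are bounded in every $C^j$. Indeed, they are the identity in (I), they are conjugate to rotations by a fixed diffeomorphism in (II), and otherwise $\varepsilon t\le1$.

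In the time $s=\varepsilon^2t\le1$, the function $\phi_s=(S_t\phi)\circ\Theta_{-\varepsilon t}$ therefore solves a uniformly parabolic equation whose coefficients have uniformly bounded spatial derivatives. The maximum principle applied to $\sum_{i\le j}c_is^i|\nabla^i\phi_s|^2$, with suitable $c_i>0$ (Bernstein's method), gives (2.6) for $t\le N_\varepsilon$. Larger $t$ follow because $S_t$ contracts the sup norm.

In (I) and (II), Aronson's lower bound [1] shows that the transition density at $s=1$ is bounded below uniformly in $\varepsilon$. Doeblin's argument gives (2.7).

In (III), choose a smooth $w:\mathbb T\to[0,1]$ whose only critical points are a nondegenerate minimum $w(\theta_-)=0$ and a nondegenerate maximum $w(\theta_+)=1$. Then
$$\bar\omega w'\le-c\,w(1-w),\qquad w'^2\le Cw(1-w),$$
and $L_1w\le-c$ on a neighborhood $U$ of $\theta_+$. Let $r=1-w+\kappa\varepsilon$ with $\kappa\ge1$, and $V=w/(\varepsilon r)\le\varepsilon^{-2}$. We have
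$$\varepsilon^{-1}\mathcal GV=\frac{1+\kappa\varepsilon}{\varepsilon r^2}\Big[\bar\omega w'+\varepsilon L_1w+\frac{\varepsilon\sigma^2w'^2}{r}\Big].$$
Since $\varepsilon/r\le1/\kappa$, for a large fixed $\kappa$ the bracket is at most $-c\,wr+C\varepsilon\mathbf 1_{\mathbb T\setminus U}$. Hence $\varepsilon^{-1}\mathcal GV\le-cV+C$.

For fixed $R$, the set $\{V\le R\}$ is contained in $\{|\theta-\theta_-|\le C_R\sqrt\varepsilon\}$. In the variable $(\theta-\theta_-)/\sqrt\varepsilon$, the operator $\varepsilon^{-1}\mathcal G$ is uniformly elliptic with locally uniformly smooth coefficients. So $S_{1/\varepsilon}$ satisfies a minorization condition on $\{V\le R\}$, uniformly in $\varepsilon$. By Harris' theorem [15], the laws after $n$ steps of $S_{1/\varepsilon}$ from two points $\theta,\theta'$ are at total variation distance at most $Cq^n(1+V(\theta)+V(\theta'))$. This gives (2.7). $\square$

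### 2.3 Preliminary results

From now on,
$$\gamma=\varepsilon^{1/32},\qquad n_*=\lceil\varepsilon^{-1/4}\rceil,\qquad |u|_k=|u|_{k,\varepsilon/\gamma}.$$
The next two propositions use only **A-1** and **A-2**. They are proved in the Appendix.

**Proposition 2.3** *For every $k\ge1$ and $n\ge0$,*
$$\|P^nu\|_k\le Cq^n\|u\|_k+C\|u\|_{L^1}.$$

**Proposition 2.4** *For every $k\ge1$ there is $K$ such that $|P^nu|_k\le C\|u\|_K$ for all $n\ge kn_*$.*

The basin of an invariant measure $\mu$ is the set of points whose empirical measures converge weakly to $\mu$. Our main result is the following.

**Theorem 2.5** *Assume **A-1**, **A-2** and one of (I), (II), (III), and let $k\ge1$. There are $\varepsilon_0,\lambda,C>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.*

*a. The map $F_\varepsilon$ has an invariant probability measure $\mu_\varepsilon=h_\varepsilon\,dx\,d\theta$ whose basin has full Lebesgue measure, and $\|h_\varepsilon\|_k\le C$. For all $u\in H^k$ and $n\ge0$,*
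$$\Big\|P^nu-h_\varepsilon\int u\Big\|_k\le C\,e_n\|u\|_k,\qquad e_n=\begin{cases}e^{-\lambda\varepsilon^2n}&\text{in (I), (II)},\\ \min(1,\varepsilon^{-1}e^{-\lambda\varepsilon n})&\text{in (III)}.\end{cases}$$
*Moreover, for $\phi\in C^1$ and bounded measurable $\psi$,*
$$\Big|\int\phi\cdot\psi\circ F_\varepsilon^n\,d\mu_\varepsilon-\int\phi\,d\mu_\varepsilon\int\psi\,d\mu_\varepsilon\Big|\le C\,e_n\|\phi\|_{C^1}\|\psi\|_\infty .$$

*b. In regime (I), the spectral radius $r_\varepsilon$ of $P$ on $\{u\in H^k:\int u=0\}$ satisfies*
$$\lim_{\varepsilon\to0}\varepsilon^{-2}\log r_\varepsilon=-\lambda_1,$$
*where $\lambda_1=\min\{-\operatorname{Re}z:\ z\ne0\text{ is an eigenvalue of }L_1\}$.*

*c. In regimes (I) and (II), there are smooth functions $h_0>0,h_1,h_2,\dots$, independent of $\varepsilon$, such that for every $M$ and all $\varepsilon$ small enough (depending on $M$ and $k$),*
$$\Big\|h_\varepsilon-\sum_{j=0}^M\varepsilon^jh_j\Big\|_{C^k}\le C_{M,k}\,\varepsilon^{M+1}.$$

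Part b shows that the rate is optimal in (I). In (II), Proposition 5.1 below shows that a density concentrated over a short arc remains concentrated over a short arc during $c\varepsilon^{-2}$ steps, so this time scale cannot be improved either. In (III), the bound implies $e_n\le Ce^{-c\varepsilon n/\log(1/\varepsilon)}$, which is the rate of [8], and it removes the logarithm from the asymptotic rate.

We require more smoothness than [7,8]. We do not obtain mixing for drifts with several sinks, whose relaxation time is exponentially large.

## 3 Asymptotic expansion of the transfer operator

**Lemma 3.1** *There are operators $P_j=P_0R_j$, $j\ge1$, where $R_j$ is a differential operator of order at most $j$ with smooth coefficients independent of $\varepsilon$, such that for all $M,k\ge0$ and $\varepsilon\le a\le1$,*
$$\Big|Pu-\sum_{j=0}^M\varepsilon^jP_ju\Big|_{k,a}\le C(\varepsilon/a)^{M+1}|u|_{k+M+1,a}.$$

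*Proof* Let $P^{(s)}$ be the transfer operator of $F_s$ and $X_s=(DF_s)^{-1}(0,\omega)$. Differentiating $\int u\,\phi\circ F_s$ gives
$$\partial_sP^{(s)}u=-P^{(s)}\operatorname{div}(X_su). \tag{3.1}$$
By induction, $\partial_s^jP^{(s)}=j!\,P^{(s)}R_{j,s}$, where $R_{j,s}$ has order at most $j$ and coefficients smooth in $(x,\theta,s)$. Thus $|R_{j,s}u|_{k,a}\le Ca^{-j}|u|_{k+j,a}$.

For $0\le s\le\varepsilon\le a$, the map $F_s$ and its local inverses have bounded derivatives in the variables $(x,\theta/a)$. So $P^{(s)}$ is uniformly bounded for $|\cdot|_{k,a}$, and Taylor's formula concludes. $\square$

The slow variable is not a Markov chain. To obtain a closed expansion for its law, we construct at the same time a series which recovers a density from its slow marginal. Functions of $\theta$ are identified with functions on $\mathbb T^{p+d}$.

**Proposition 3.2** *There are operators*
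$$E_jm=\sum_{|\beta|\le j}e_{j,\beta}(x,\theta)\,\partial^\beta m(\theta)$$
*and differential operators $A_j$ of order at most $j$ on $\mathbb T^d$, all with smooth coefficients, such that $E_0m=\rho m$, $A_0=I$, and $\Pi E_j=0$, $A_j1=0$ for $j\ge1$. Moreover, if*
$$E^{(M)}=\sum_{j\le M}\varepsilon^jE_j,\qquad A^{(M)}=\sum_{j\le M}\varepsilon^jA_j,\qquad \mathcal R=PE^{(M)}-E^{(M)}A^{(M)*},$$
*then for $\varepsilon\le a\le1$,*
$$|\mathcal Rm|_{k,a}\le C(\varepsilon/a)^{M+1}|m|_{k+2M+1,a}. \tag{3.2}$$

*Proof* We solve $PE=EA^*$ in formal power series. At order zero the equation is $P_0(\rho m)=\rho m$. At order $j\ge1$ it is
$$(I-P_0)E_j=\sum_{i=1}^j\big(P_iE_{j-i}-E_{j-i}A_i^*\big). \tag{3.3}$$
Suppose that the terms of order less than $j$ are known, and set
$$A_j^*=\Pi\sum_{i=1}^jP_iE_{j-i}. \tag{3.4}$$
This is a differential operator of order at most $j$. Since $P$ preserves the integral, $\int P_iv=0$ for $i\ge1$, so $A_j1=0$.

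The right-hand side of (3.3), applied to $m$, has the form $\sum_{|\beta|\le j}g_\beta\partial^\beta m$ with smooth $g_\beta$. By (3.4) it is annihilated by $\Pi$ for every $m$, so $\Pi g_\beta=0$. By Lemma 2.1, the functions $e_{j,\beta}=\sum_{n\ge0}P_0^ng_\beta$ are smooth, and they solve (3.3).

Finally, $\mathcal Rm$ is the sum of $(P-\sum_{j\le M}\varepsilon^jP_j)E^{(M)}m$ and of terms $\varepsilon^jg\,\partial^\beta m$ with $g$ smooth, $M<j\le2M$ and $|\beta|\le j$. Lemma 3.1 gives (3.2). $\square$

## 4 Modified generator

### 4.1 Formal series analysis

As in [6,17], the modified generator is the formal series $\sum_{j\ge0}\varepsilon^{j+1}L_j$ whose exponential is $\sum_j\varepsilon^jA_j$. Its first terms are $L_0=A_1$ and $L_1=A_2-\frac12A_1^2$. The next lemma shows that this agrees with (2.5), and defines $b$.

**Lemma 4.1** *We have $A_1=\bar\omega\cdot\nabla$ and $A_2-\frac12A_1^2=\frac12\sigma^2:\nabla^2+b\cdot\nabla$ for a smooth vector field $b$. Moreover, for $M\ge6$,*
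$$\|(A^{(M)}-S_1)\phi\|_\infty\le C\sum_{j=3}^M\varepsilon^j\|\phi\|_{C^j}. \tag{4.1}$$

*Proof* By (3.4), $\int m\,A_j\phi$ is the coefficient of $\varepsilon^j$ in $\int(Em)\,\phi(\theta+\varepsilon\omega)\,dx\,d\theta$. This gives $A_1=\bar\omega\cdot\nabla$ and
$$\int m\,A_2\phi=\frac12\int\rho m\,(\omega\otimes\omega):\nabla^2\phi+\int(E_1m)\,\omega\cdot\nabla\phi .$$
The slow component of $X_0$ is $\omega$. By (3.1), the part of $P_1E_0m-E_0A_1^*m$ which involves $\nabla m$ is therefore $-P_0(\rho\hat\omega)\cdot\nabla m$. Hence
$$E_1m=-\sum_{j\ge1}P_0^j(\rho\hat\omega)\cdot\nabla m+e_{1,0}\,m .$$
After an integration by parts in $\theta$, the second order part of $A_2$ is found to be $\frac12(\bar\omega\otimes\bar\omega+\sigma^2):\nabla^2$. Since $A_21=0$, the formula for $L_1$ follows.

Finally, $\|S_1\phi-\phi-\mathcal G\phi-\frac12\mathcal G^2\phi\|_\infty\le\|\mathcal G^3\phi\|_\infty$. The terms of order $0$, $1$ and $2$ in $\varepsilon$ coincide with those of $A^{(M)}\phi$. Each remaining term of order $\varepsilon^j$ contains at most $j$ derivatives, which gives (4.1). $\square$

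### 4.2 Approximate solution of the modified flow

We now show that, after a short initial layer, every orbit of $P$ follows the modified flow. The drift $\bar\omega$ is arbitrary here.

**Theorem 4.2** *Let $M\ge0$. There are $K$ and $n_0\le C\varepsilon^{-1/4}$ such that, for $u\in H^K$, the functions $u_n=P^nu$ and $m_n=\Pi u_n$ satisfy, for all $n\ge n_0$,*
$$\|u_n-E^{(M)}m_n\|_{L^1}+\|m_{n+1}-A^{(M)*}m_n\|_{L^1}\le C\gamma^{M+1}\|u\|_K .$$

*Proof* Let $z_n=u_n-E^{(M)}m_n$, so that $\Pi z_n=0$. We have
$$u_{n+1}=E^{(M)}A^{(M)*}m_n+\mathcal Rm_n+Pz_n .$$
We apply $\Pi$ and $I-E^{(M)}\Pi$ to this identity. Since $\Pi E^{(M)}=I$ and $\Pi P_0z_n=0$, we get
$$m_{n+1}-A^{(M)*}m_n=\Pi(\mathcal Rm_n+Pz_n), \tag{4.2}$$
$$z_{n+1}=P_0z_n+g_n,\qquad g_n=(I-E^{(M)}\Pi)\big(\mathcal Rm_n+(P-P_0)z_n\big). \tag{4.3}$$
Note that $\Pi g_n=0$. Lemma 3.1 and (3.2), with $a=\varepsilon/\gamma$, give
$$|g_n|_{k+p+1}\le C\gamma^{M+1}|m_n|_{k+p+3M+2}+C\gamma|z_n|_{k+p+M+2}. \tag{4.4}$$

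Set $k_i=(M+p+2)(M+1-i)$ for $0\le i\le M+1$. Take $K$ from Proposition 2.4 with $k=k_0+2M$, and normalize $\|u\|_K=1$. For $n\ge n_1=(k_0+2M)n_*$, we then have $|m_n|_{k_0+2M}+|z_n|_{k_0}\le C$.

Let $\ell=\lceil\log^2\varepsilon\rceil$ and $Z_i=\sup_{n\ge n_1+i\ell}|z_n|_{k_i}$. By (4.3),
$$z_n=P_0^\ell z_{n-\ell}+\sum_{j<\ell}P_0^jg_{n-1-j}.$$
Lemma 2.1 and (4.4) yield $Z_{i+1}\le C(q^\ell+\gamma)Z_i+C\gamma^{M+1}$. Since $q^\ell\le\gamma$ and $Z_0\le C$, we obtain $Z_{M+1}\le C\gamma^{M+1}$. This bounds $\|z_n\|_{L^1}$ for $n\ge n_0=n_1+(M+1)\ell$. The second estimate follows from (4.2) and (3.2). $\square$

## 5 Asymptotic expansion of the invariant measure and long time behavior

We first compare $F_\varepsilon$ with the diffusion in total variation, over times longer than $N_\varepsilon$.

**Proposition 5.1** *For any $\bar\omega$ there is $c>0$ such that, for $\varepsilon^{-1}\le n\le\varepsilon^{-1/4}N_\varepsilon$ and $u\in H^1$,*
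$$\|P^nu-\rho\,S_n^*\Pi u\|_{L^1}\le C\varepsilon^c\|u\|_1 .$$

*Proof* We apply Theorem 4.2 with $M=95$, so that $\gamma^{M+1}=\varepsilon^3$. Assume first that $\|u\|_K=1$. Let $\phi$ be a smooth function on $\mathbb T^d$ with $\|\phi\|_\infty\le1$, and set
$$\ell=\lceil\gamma^{-1/2}\rceil,\qquad\phi_j=S_{n-j+\ell}\,\phi\quad(0\le j\le n).$$

For $n_0\le j<n$, we have $\phi_j=S_1\phi_{j+1}$. Theorem 4.2, (4.1) and (2.6) give
$$\Big|\int m_{j+1}\phi_{j+1}-\int m_j\phi_j\Big|\le C\varepsilon^3+C\|(A^{(M)}-S_1)\phi_{j+1}\|_\infty\le C\varepsilon^3+C\min(n-j-1+\ell,N_\varepsilon)^{-3/2}.$$
Summing over $j$, we obtain
$$\Big|\int m_n\,S_\ell\phi-\int m_{n_0}\phi_{n_0}\Big|\le C\big(n\varepsilon^3+\ell^{-1/2}+nN_\varepsilon^{-3/2}\big)\le C\gamma^{1/4}. \tag{5.1}$$

At the final time, Proposition 2.4 gives $\|\mathcal G^*m_n\|_{L^1}\le C\gamma$. Hence
$$\Big|\int m_n(S_\ell\phi-\phi)\Big|\le\ell\,\|\mathcal G^*m_n\|_{L^1}\le C\gamma^{1/2}.$$

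At the initial time, (2.6) gives $\|S_t\phi\|_{C^j}\le C\varepsilon^{-j/2}$ for $t\ge1/(2\varepsilon)$. The slow variable moves by at most $C\varepsilon n_0$ in $n_0$ steps, so
$$\Big|\int(m_{n_0}-m_0)\phi_{n_0}\Big|\le C\varepsilon^{1/2}n_0\le C\varepsilon^{1/4}.$$
For the same $t$ we have $\|\mathcal GS_t\phi\|_\infty\le C\varepsilon^{1/2}$, so
$$\|\phi_{n_0}-S_n\phi\|_\infty\le C\varepsilon^{1/2}(n_0+\ell)\le C\varepsilon^{1/4}.$$

Together with (5.1), these bounds show that $\|m_n-S_n^*m_0\|_{L^1}\le C\gamma^{1/4}$. Theorem 4.2 and Proposition 2.4 also give $\|u_n-\rho m_n\|_{L^1}\le C\gamma$. We have proved
$$\|P^nu-\rho S_n^*\Pi u\|_{L^1}\le C\varepsilon^{1/128}\|u\|_K .$$

For $u\in H^1$, let $u_\tau$ be a mollification of $u$ at the scale $\tau$ in $x$ and $\tau\varepsilon$ in $\theta$. By (2.3),
$$\|u-u_\tau\|_{L^1}\le C\tau\|u\|_1,\qquad\|u_\tau\|_K\le C\tau^{-K-p-d}\|u\|_{L^1}.$$
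Both $P^n$ and $\rho S_n^*\Pi$ contract $L^1$. We conclude by taking $\tau=\varepsilon^c$ with $1/c=128(K+p+d+1)$. $\square$

Next we construct the modified invariant density.

**Proposition 5.2** *In regimes (I) and (II), there are smooth functions $\pi_j$ on $\mathbb T^d$ with $\pi_0>0$, $\int\pi_0=1$ and $\int\pi_j=0$ for $j\ge1$, such that*
$$h^{(M)}=E^{(M)}\sum_{j\le M}\varepsilon^j\pi_j$$
*satisfies $\int h^{(M)}=1$ and $\|Ph^{(M)}-h^{(M)}\|_{H^k}\le C\varepsilon^{M+1}$ for all $M$ and $k$.*

*Proof* By (3.2) with $a=1$ and the Sobolev embedding, it suffices to solve $A^*\pi=\pi$ in formal power series. Recall that $\int A_i^*v=0$ for $i\ge1$.

In (I), we have $A_1=0$ and $A_2=L_1$. The equations are
$$L_1^*\pi_j=-\sum_{i=3}^{j+2}A_i^*\pi_{j+2-i}.$$
We take for $\pi_0$ the invariant density of the elliptic operator $L_1$. The other equations have right-hand sides of zero mean, and are solved by the Fredholm alternative.

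In (II), the equations are
$$(\bar\omega\pi_j)'=\sum_{i=2}^{j+1}A_i^*\pi_{j+1-i}.$$
The right-hand sides have zero mean, so $\pi_j$ exists and is determined up to a multiple of $1/\bar\omega$. This multiple is fixed by the value of $\int\pi_j$. $\square$

*Proof of Theorem 2.5* **a.** Let $\int u=0$ and $n'=\lceil\log^2\varepsilon\rceil$. For $n$ in the range of Proposition 5.1, that proposition, Proposition 2.3 and (2.7) give
$$\|P^{n+n'}u\|_k\le Cq^{n'}\|P^nu\|_k+C\|P^nu\|_{L^1}\le C\big(\varepsilon^c+C_\varepsilon e^{-\lambda n/N_\varepsilon}\big)\|u\|_k .$$
We may assume that $c\le1$. In (I) and (II), take $n=\lceil T\varepsilon^{-2}\rceil$ with $T$ large and fixed. The last factor is then at most $1/2$. In (III), take $n=\lceil T\varepsilon^{-1}\log(1/\varepsilon)\rceil$. The factor is then at most $\varepsilon^{c/2}$.

We iterate this contraction and use the bound $\sup_j\|P^ju\|_k\le C\|u\|_k$. This gives
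$$\|P^ju\|_k\le Ce_j\|u\|_k\qquad\text{for all }j\ge0\text{ if }\textstyle\int u=0. \tag{5.2}$$

Applied to $P1-1$, (5.2) shows that $P^j1$ converges in $H^k$ to an invariant probability density $h_\varepsilon$. By Proposition 2.3, $\|h_\varepsilon\|_k\le C$. Applying (5.2) to $u-h_\varepsilon\int u$ gives the first estimate. The bound on correlations is the case $k=1$, $u=\phi h_\varepsilon$.

By density, $P^ju\to h_\varepsilon\int u$ in $L^1$ for all $u\in L^1$. Thus $\mu_\varepsilon$ is mixing, and its basin $\mathcal B$ has $\mu_\varepsilon(\mathcal B)=1$. Since $F_\varepsilon^{-1}\mathcal B=\mathcal B$, we get $\operatorname{Leb}(\mathcal B)=\int_{\mathcal B}P^j1\to1$.

**b.** We work on the complex functions of zero mean, with the norm $\|\cdot\|_k$. Let $n=\lfloor\varepsilon^{-2}\rfloor$ and $Hu=\rho\,e^{L_1^*}\Pi u$. The operator $H$ does not depend on $\varepsilon$, maps $L^1$ boundedly into every $C^j$, and satisfies $P_0H=H$.

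By Proposition 5.1, $\|P^nu-Hu\|_{L^1}\le C\varepsilon^c\|u\|_k$. By Proposition 2.3, $\|P^{n'}(P^n-H)u\|_k\le C\varepsilon^c\|u\|_k$. By Lemma 3.1 and a telescoping sum, $\|(P^{n'}-I)Hu\|_k\le Cn'\varepsilon\|u\|_k$. Hence the operator norm of $P^{n+n'}-H$ tends to $0$.

Let $\Sigma$ be the spectrum of the compact operator $e^{L_1^*}$ on the zero mean functions of $L^1(\mathbb T^d)$. It contains $0$, and its largest modulus is $e^{-\lambda_1}$. The nonzero points of $\Sigma$ are the nonzero eigenvalues of $H$, and
$$(z-H)^{-1}=z^{-1}\big(I+\rho\,e^{L_1^*}(z-e^{L_1^*})^{-1}\Pi\big).$$
This resolvent is bounded for $\|\cdot\|_k$, uniformly in $\varepsilon$, when $z$ stays at a fixed distance from $\Sigma$.

The spectrum of $P^{n+n'}$ therefore lies in any given neighborhood of $\Sigma$ when $\varepsilon$ is small. By stability of Riesz projections, it also meets every given disc centered at a nonzero point of $\Sigma$. Thus $r_\varepsilon^{n+n'}\to e^{-\lambda_1}$, while $\varepsilon^2(n+n')\to1$.

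**c.** The function $Ph^{(M)}-h^{(M)}$ has zero mean, and
$$h_\varepsilon-h^{(M)}=\sum_{j\ge0}P^j(Ph^{(M)}-h^{(M)}).$$
By (5.2), Proposition 5.2 and (2.4),
$$\|h_\varepsilon-h^{(M)}\|_{H^k}\le C\varepsilon^{M-1-k-d/2}.$$
Since $M$ and $k$ are arbitrary, the Sobolev embedding gives the expansion, with $h_j=\sum_{i\le j}E_i\pi_{j-i}$. In particular $h_0=\rho\pi_0>0$. $\square$

## A Appendix: Proof of Propositions 2.3 and 2.4

### A.1 Notations

We use the variable $\vartheta=\theta/\varepsilon$ and work on $\mathbb X=\mathbb T^p\times(\mathbb R^d/\varepsilon^{-1}\mathbb Z^d)$. Sobolev norms are taken in $(x,\vartheta)$, and we drop the common factor $\varepsilon^d$ from $\|\cdot\|_k$ and $\|\cdot\|_{L^1}$. The map $F_\varepsilon$ becomes
$$\Phi(x,\vartheta)=\big(f(x,\varepsilon\vartheta),\ \vartheta+\omega(x,\varepsilon\vartheta)\big).$$
For $\theta\in\mathbb T^d$, we also consider the frozen map
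$$\Phi_\theta(x,\vartheta)=\big(f(x,\theta),\ \vartheta+\omega(x,\theta)\big),$$
with transfer operator $P_{[\theta]}$. All these maps, and their local inverses, have uniformly bounded derivatives of every order. They move $\vartheta$ by at most $\|\omega\|_\infty$.

We fix a smooth partition of unity $(\psi_Q)$ in $\vartheta$, with $\psi_Q\ge0$ supported in the union of the rescaled cube $Q$ and its neighbors, and with uniformly bounded derivatives. Then $\sum_Q\|\psi_Qu\|_k\le C\|u\|_k$.

### A.2 Transversality

When $\theta$ is fixed, we write $f$ for $f_\theta$ and $\omega_\eta$ for $\eta\cdot\omega(\cdot,\theta)$.

**Lemma A.1** *If $\eta\ne0$, there is no continuous $\alpha:\mathbb T^p\to\mathbb R^p$ such that*
$$Df^\top(\alpha\circ f)-\alpha=\nabla\omega_\eta. \tag{A.1}$$

*Proof* Let $\tilde f$ be a lift of $f$ to $\mathbb R^p$. Its inverse is a contraction. Iterating (A.1) gives $\alpha=\sum_{j\ge1}\nabla(\omega_\eta\circ\tilde f^{-j})$, with uniform convergence. So $\alpha=\nabla g$ with $g\in C^1(\mathbb R^p)$, and $g\circ\tilde f-g-\omega_\eta$ is constant.

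In particular $g\circ\tilde f-g$ is bounded. The point $\tilde f^{-j}x$ enters a fixed ball after $O(\log(2+|x|))$ steps, so $g(x)=O(\log(2+|x|))$. Since $\nabla g$ is periodic, $g$ is the sum of a linear and a periodic function, and the linear part must vanish. This contradicts **A-2**. $\square$

Consider the Markov chain $x=y_0,y_1,y_2,\dots$ which moves from a point $x$ to $y\in f^{-1}x$ with probability $\rho(y)/(\rho(x)|\det Df(y)|)$. Set
$$\Omega_n=\sum_{j=1}^nDf^j(y_j)^{-\top}\nabla\omega_\eta(y_j).$$
For $|\eta|\le1$ we have $|\Omega_n|\le C$ and $|\Omega_n-\Omega_\infty|\le C\Lambda^{-n}$. Hence the law $\nu_{\theta,x,\eta}$ of $\Omega_\infty$ depends continuously on $(\theta,x,\eta)$ for the weak topology.

**Lemma A.2** *If $\eta\ne0$, the measure $\nu_{\theta,x,\eta}$ has no atom.*

*Proof* Fix $\theta$ and $\eta$, and write $\nu_x$. The function $(x,v)\mapsto\nu_x(\{v\})$ is upper semicontinuous and vanishes for large $|v|$. Suppose that its maximum is positive, and let $\Gamma$ be the compact set where the maximum is attained.

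Put $B_y(v)=Df(y)^{-\top}(v+\nabla\omega_\eta(y))$. Then $\nu_x$ is a convex combination, with positive weights, of the measures $(B_y)_*\nu_y$, $y\in f^{-1}x$. So $(x,v)\in\Gamma$ implies $(y,B_y^{-1}v)\in\Gamma$ for every preimage $y$.

It follows that, along every backward orbit, $v=B_{y_1}\circ\dots\circ B_{y_n}(v_n)$ with $v_n$ bounded. Letting $n\to\infty$ gives $v=\Omega_\infty$ along every backward orbit, that is, $\nu_x=\delta_v$.

The projection of $\Gamma$ on $\mathbb T^p$ is closed and backward invariant, hence equal to $\mathbb T^p$. Thus $\nu_x=\delta_{\alpha(x)}$ for all $x$, with $\alpha$ continuous and $\alpha(fy)=B_y(\alpha(y))$. This is (A.1), a contradiction. $\square$

Fix $k\ge1$. For $\Psi=\Phi$ or $\Psi=\Phi_\theta$, let
$$\kappa_n(\Psi)=\sup_{z\in\mathbb X,\ |\zeta|=1}\ \sum_{\Psi^ny=z}|\det D\Psi^n(y)|^{-1}\,|D\Psi^n(y)^\top\zeta|^{-2k}.$$

**Lemma A.3** *We have $\sup_\theta\kappa_n(\Phi_\theta)\to0$ as $n\to\infty$. For fixed $n$, $\limsup_{\varepsilon\to0}\kappa_n(\Phi)\le\sup_\theta\kappa_n(\Phi_\theta)$.*

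*Proof* Let $\zeta=(\xi,\eta)$ with $|\zeta|=1$. At the preimage under $\Phi_\theta^n$ whose fast coordinate is $y_n$, the chain rule gives
$$(D\Phi_\theta^n)^\top\zeta=\big(Df^n(y_n)^\top(\xi+\Omega_n),\ \eta\big).$$
Its norm is at least $\max(\Lambda^n|\xi+\Omega_n|,|\eta|)$. Since $|\Omega_n|\le C|\eta|$, it is also at least $c>0$. The weight $|\det Df^n(y_n)|^{-1}$ is at most $C$ times the probability of the path $(y_1,\dots,y_n)$. Therefore, for every $\tau>0$,
$$\kappa_n(\Phi_\theta)\le C(\Lambda^n\tau)^{-2k}+C\sup_{x,\,|\zeta|=1}\nu_{\theta,x,\eta}\big(\bar B(-\xi,\tau+C\Lambda^{-n})\big).$$
We have $\nu_{\theta,x,\eta}(\{-\xi\})=0$ for all $|\zeta|=1$. This is Lemma A.2 if $\eta\ne0$, and $\nu_{\theta,x,0}=\delta_0$ otherwise. By compactness and weak continuity, the mass of $\bar B(-\xi,r)$ tends to $0$ with $r$, uniformly in $(\theta,x,\zeta)$. Letting $n\to\infty$ and then $\tau\to0$ proves the first claim.

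The preimages of $(x,\vartheta)$ under $\Phi$ are the points $(y,\vartheta+s)$ with
$$f(y,\theta+\varepsilon s)=x,\qquad s+\omega(y,\theta+\varepsilon s)=0,$$
where $\theta=\varepsilon\vartheta$. For $\varepsilon=0$ and fixed $\theta$, these equations describe the preimages under $\Phi_\theta$. By the implicit function theorem and compactness, for fixed $n$ the preimages under $\Phi^n$ and $\Phi_\theta^n$ are in bijection, and the corresponding Jacobian matrices differ by $O(\varepsilon)$ uniformly. This proves the second claim. $\square$

### A.3 Proof of Proposition 2.3

Let $\mathcal K$ be $P$ or $P_{[\theta]}$, and let $\Psi$ be the corresponding map.

**Lemma A.4** *For every $k\ge1$ there is $n$ such that*
$$\|\mathcal K^nu\|_{H^k}\le\tfrac14\|u\|_{H^k}+C\|u\|_{H^{k-1}}. \tag{A.2}$$

*Proof* We freeze coefficients, as in the proof of Gårding's inequality. Fix $n$. Cover $\mathbb X$ by balls $B_i$ of center $z_i$ and small radius $\tau$, with overlap bounded independently of $\tau$. Take a subordinate partition of unity $0\le\chi_i\le1$ whose derivatives are bounded in terms of $\tau$.

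Fix $i$. For $y\in\Psi^{-n}z_i$, let $g_y$ be the inverse branch of $\Psi^n$ on $B_i$ through $y$, and set
$$J_y=|\det Dg_y|,\qquad p_y=J_y(z_i),\qquad G_y=D\Psi^n(y),\qquad v_y=\chi_i\cdot(u\circ g_y).$$
Let $U_i=\Psi^{-n}B_i$. We write $\mathcal E_i$ for any quantity bounded by
$$C_n\tau\|u\|_{H^k(U_i)}+C_{n,\tau}\|u\|_{H^{k-1}(U_i)},$$
and $\nabla^k$ for the full tensor of derivatives of order $k$.

Since $\chi_i\mathcal K^nu=\sum_yJ_yv_y$ and $|J_y-p_y|\le C_n\tau$ on $B_i$,
$$\|\nabla^k(\chi_i\mathcal K^nu)\|_{L^2}\le\Big\|\sum_yp_y\nabla^kv_y\Big\|_{L^2}+\mathcal E_i .$$
We regard the $v_y$ as compactly supported functions on $\mathbb R^{p+d}$. By the Cauchy–Schwarz inequality, for $\zeta\ne0$,
$$|\zeta|^{2k}\Big|\sum_yp_y\hat v_y(\zeta)\Big|^2\le\Big(\sum_yp_y\frac{|\zeta|^{2k}}{|G_y^\top\zeta|^{2k}}\Big)\sum_yp_y|G_y^\top\zeta|^{2k}|\hat v_y(\zeta)|^2 .$$
The first factor on the right is at most $\kappa_n(\Psi)$. By Plancherel's theorem,
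$$\Big\|\sum_yp_y\nabla^kv_y\Big\|_{L^2}^2\le\kappa_n(\Psi)\sum_yp_y\|(G_y^\top\nabla)^kv_y\|_{L^2}^2 .$$

On $B_i$ we have $Dg_y\,G_y=I+O(C_n\tau)$. By the chain rule, $(G_y^\top\nabla)^kv_y$ equals $\chi_i\cdot(\nabla^ku)\circ g_y$ up to a term of $L^2$ norm $\mathcal E_i$. Also $p_y\le2J_y$ on $B_i$ for small $\tau$. Changing variables in each branch, we get
$$\|\nabla^k(\chi_i\mathcal K^nu)\|_{L^2}\le\sqrt{2\kappa_n(\Psi)}\,\|\nabla^ku\|_{L^2(U_i)}+\mathcal E_i .$$

The sets $U_i$ have the same overlap as the $B_i$. We square, sum over $i$, and add the bound $\|\mathcal K^nu\|_{H^{k-1}}\le C_n\|u\|_{H^{k-1}}$. This gives
$$\|\mathcal K^nu\|_{H^k}^2\le\big(C\kappa_n(\Psi)+C_n\tau^2\big)\|u\|_{H^k}^2+C_{n,\tau}\|u\|_{H^{k-1}}^2,$$
where $C$ does not depend on $n$. By Lemma A.3, it remains to choose $n$ large, and then $\tau$ and $\varepsilon$ small. $\square$

*Proof of Proposition 2.3* Interpolating on each cell, we have $\|u\|_{H^{k-1}}\le\tau\|u\|_{H^k}+C_\tau\|u\|_{L^1}$ on $\mathbb X$, uniformly in $\varepsilon$. We insert this in (A.2) and iterate, using that $\mathcal K$ contracts $L^1$. This yields, for all $n$,
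$$\|\mathcal K^nu\|_{H^k}\le Cq^n\|u\|_{H^k}+C\|u\|_{L^1}.$$
For $n\ge1$, the support of $\mathcal K^n(\psi_Qu)$ meets at most $Cn^d$ cells. Hence
$$\|\mathcal K^nu\|_k\le Cn^{d/2}\sum_Q\|\mathcal K^n(\psi_Qu)\|_{H^k}\le Cn^{d/2}\big(q^n\|u\|_k+\|u\|_{L^1}\big).$$
We fix $n$ with $Cn^{d/2}q^n\le\frac12$ and iterate once more. This proves Proposition 2.3, both for $P$ and for $P_{[\theta]}$. $\square$

### A.4 Smoothing for the frozen maps

**Lemma A.5** *For every $r\ge1$ there is $K$ such that, for all $n\ge1$ and $i\le d$,*
$$\|\partial_{\vartheta_i}^rP_{[\theta]}^nu\|_{L^2}\le Cn^{-r/2}\|u\|_{H^K}.$$

*Proof* For $\eta\in2\pi\varepsilon\mathbb Z^d$, we have
$$P_{[\theta]}(v(x)e^{i\eta\cdot\vartheta})=(T_{\theta,\eta}v)(x)\,e^{i\eta\cdot\vartheta},\qquad T_{\theta,\eta}v=T_\theta(e^{-i\omega_\eta}v).$$
Let $K=r+p+2$. On functions $ve^{i\eta\cdot\vartheta}$ with $|\eta|\ge R$, the $H^{K-1}$ norm is at most $C/R$ times the $H^K$ norm. For $R$ large, (A.2) then shows that $P_{[\theta]}^n$ has norm at most $Cq^n$ in $H^K$ on these functions.

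By Parseval's identity and the embedding $H^K(\mathbb T^p)\subset C^1$, it is now enough to prove that
$$\|T_{\theta,\eta}^n\|_{C^1\to C^1}\le Ce^{-cn|\eta|^2}\qquad\text{for }\eta\in\mathbb R^d,\ |\eta|\le R. \tag{A.3}$$

For small $\eta$, we use analytic perturbation theory [16], which is uniform in $\theta$ by (2.1). The operator $T_{\theta,\eta}$ has a simple leading eigenvalue
$$\exp\big(-i\eta\cdot\bar\omega-\tfrac12\eta\cdot\sigma^2\eta+O(|\eta|^3)\big),$$
with uniformly bounded projection, and the powers of the remaining part are $O(q^n)$. Since $\sigma^2>0$, this gives (A.3) for $|\eta|\le\eta_0$, for some $\eta_0>0$.

Let $\eta_0\le|\eta|\le R$. Differentiating along inverse branches gives the classical bounds
$$\|T_{\theta,\eta}^nv\|_\infty\le C\|v\|_\infty,\qquad\|T_{\theta,\eta}^nv\|_{C^1}\le C\Lambda^{-n}\|v\|_{C^1}+C\|v\|_\infty. \tag{A.4}$$
If the spectral radius of $T_{\theta,\eta}$ on $C^1$ were $1$, quasi-compactness would give an eigenfunction $v$ with an eigenvalue $e^{is}$. Then $|v|\le T_\theta|v|$, and both sides have the same integral, so $|v|$ is a multiple of $\rho$. Equality in the triangle inequality shows that $g=v/|v|$ satisfies $e^{-i\omega_\eta}g=e^{is}g\circ f$. The field $\alpha=-\operatorname{Im}(\nabla g/g)$ would solve (A.1), which is impossible.

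So $\|T_{\theta,\eta}^n\|_{C^1\to C^0}\to0$ at each such $(\theta,\eta)$. For fixed $n$, this norm is continuous in $(\theta,\eta)$. By (A.4), each such point has a neighborhood on which $\|T_{\theta,\eta}^{2n}\|_{C^1\to C^1}\le\frac12$ for some $n$. Compactness gives (A.3). $\square$

### A.5 Proof of Proposition 2.4

**Lemma A.6** *For every $k$ there is $K$ such that $\|\partial_{\vartheta_i}P^{n_*}u\|_k\le C\gamma\|u\|_K$ for $i\le d$.*

*Proof* Using the partition $(\psi_Q)$, we may assume that $u$ is supported where $|\varepsilon\vartheta-\theta|\le C\varepsilon$, for some $\theta$. We normalize $\|u\|_K=1$, with $K$ large, and write $n=n_*$.

The function $v=P_{[\theta]}^nu$ is supported in at most $Cn^d$ cells. Lemma A.5 with $r=2d$ gives
$$\|\partial_{\vartheta_i}^rv\|_{L^1}\le Cn^{d/2-r/2}=Cn^{-r/4}.$$
The Landau–Kolmogorov inequality
$$\|\partial_{\vartheta_i}v\|_{L^1}\le C\|v\|_{L^1}^{1-1/r}\|\partial_{\vartheta_i}^rv\|_{L^1}^{1/r}$$
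has a constant independent of the period, and gives $\|\partial_{\vartheta_i}v\|_{L^1}\le Cn^{-1/4}$. By the interpolation inequality in (2.3) and Proposition 2.3 for $P_{[\theta]}$,
$$\|\partial_{\vartheta_i}v\|_k\le Cn^{-1/8}\le C\gamma. \tag{A.5}$$

For $j\le n$, the function $P^ju$ is supported where $|\varepsilon\vartheta-\theta|\le C\varepsilon n$. On this region, join $\Phi_\theta$ to $\Phi$ by the maps $\Psi_s$, $0\le s\le1$, obtained by replacing $\varepsilon\vartheta$ with $\theta+s(\varepsilon\vartheta-\theta)$ in the arguments of $f$ and $\omega$. The vector field $(D\Psi_s)^{-1}\partial_s\Psi_s$ is $O(\varepsilon n)$ in $C^1$. As in (3.1), we deduce
$$\|(P-P_{[\theta]})P^ju\|_{L^1}\le C\varepsilon n\|P^ju\|_1\le C\varepsilon n .$$
Since $P_{[\theta]}$ contracts $L^1$, a telescoping sum gives $\|P^nu-v\|_{L^1}\le C\varepsilon n^2\le C\varepsilon^{1/2}$. Interpolating again, we get $\|P^nu-v\|_{k+1}\le C\varepsilon^{1/4}$. Together with (A.5), this proves the lemma. $\square$

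*Proof of Proposition 2.4* Let $V_i$ be the unit vector in the direction $\vartheta_i$. Then $(D\Phi)^{-1}V_i=V_i-\varepsilon Y_i$, where
$$Y_i=(D\Phi)^{-1}(\partial_{\theta_i}f,\partial_{\theta_i}\omega)$$
is a smooth function of $(x,\theta,\varepsilon)$. By (2.2), $[\partial_{\vartheta_i},P]u=-\varepsilon P\operatorname{div}(Y_iu)$. Each further commutation with $\partial_\vartheta$ produces another factor $\varepsilon$. Hence
$$[\partial_\vartheta^\beta,P]=\sum_{\beta'<\beta}\varepsilon^{|\beta-\beta'|}\,P\,R_{\beta,\beta'}\,\partial_\vartheta^{\beta'}, \tag{A.6}$$
where the $R_{\beta,\beta'}$ are differential operators in $(x,\vartheta)$ of order at most $|\beta|$, with uniformly smooth coefficients.

Set
$$\|u\|_{k,r}=\sum_{|\beta|\le r}\gamma^{-|\beta|}\|\partial_\vartheta^\beta u\|_k .$$
We claim that for all $k\ge1$ and $r\ge0$ there is $K$ such that, for $n\le n_*$,
$$\|P^nu\|_{k,r}\le C\|u\|_{K,r}, \tag{A.7}$$
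$$\|[\partial_\vartheta^\beta,P^n]u\|_k\le C\gamma^{r+1}\|u\|_{K,r-1}\qquad\text{if }|\beta|=r\ge1. \tag{A.8}$$

For $r=0$, (A.7) is Proposition 2.3. Suppose that (A.7) holds for $r-1$ and all $k$, and let $|\beta|=r$. Since $\varepsilon\le\gamma$, (A.6) gives
$$\|[\partial_\vartheta^\beta,P]v\|_k\le C\varepsilon\gamma^{r-1}\|v\|_{k+r,r-1}.$$
We write
$$[\partial_\vartheta^\beta,P^n]=\sum_{j<n}P^{n-1-j}[\partial_\vartheta^\beta,P]P^j,$$
and use Proposition 2.3, the induction hypothesis and $n\varepsilon\le C\gamma^2$. This proves (A.8). Then (A.7) for $r$ follows from (A.8) and Proposition 2.3.

Now let $|\beta|=r$. We have
$$\partial_{\vartheta_i}\partial_\vartheta^\beta P^{n_*}u=\partial_{\vartheta_i}P^{n_*}\partial_\vartheta^\beta u+\partial_{\vartheta_i}[\partial_\vartheta^\beta,P^{n_*}]u .$$
By Lemma A.6 and (A.8), both terms have $\|\cdot\|_k$ norm at most $C\gamma^{r+1}\|u\|_{K,r}$. With (A.7), we obtain
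$$\|P^{n_*}u\|_{k,r+1}\le C\|u\|_{K,r}.$$

Applying this $k$ times gives $\|P^{kn_*}u\|_{k,k}\le C\|u\|_K$ for some $K$. For $n\ge kn_*$, we replace $u$ by $P^{n-kn_*}u$ and use Proposition 2.3. Finally, in the normalization of Section 2, (2.3) gives $|v|_k\le C\|v\|_{k,k}$. $\square$
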